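\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\dbC{{\mathbb C}}\def\dbP{{\mathbb P}}
\def\calI{{\mathcal I}}\def\calO{{\mathcal O}}
\def\grm{{\mathfrak m}}
\def\le{\leqslant} \def\ge{\geqslant}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title{Projective manifolds of subexponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a non-degenerate complex projective manifold of dimension $n$, codimension $c$ and degree $d$. When $X$ has Picard number one and $d\le 2^{n/4}$, we prove the sharp bound $c\le \log_2d$. More generally, every manifold with $d\le 2^{n/5}$ is generically fibred, over a base of dimension $b$, by manifolds having codimension $e$ in their linear spans, where $b+e\le \log_2d$. We also establish the inequality $d\ge 2^c$ predicted by Hartshorne's conjecture whenever $n\ge 3c-2$, and the conjecture itself when $n\ge 3c$ and $d<3\cdot 2^{c-1}$.
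\end{abstract}
\maketitle

\section{Introduction}
The degree of a projective variety limits the size of the space that it can span, and the description of varieties of small degree is among the oldest problems in projective geometry. We study this problem for a non-degenerate complex manifold $X\subseteq \dbP^{n+c}$ of dimension $n\ge 1$ and degree $d$. The classical inequality $d\ge c+1$ is attained by rational normal scrolls in every dimension. A non-degenerate complete intersection, by contrast, satisfies
\begin{equation}\label{1.1}
d\ge 2^c,
\end{equation}
with equality for an intersection of quadrics. Hartshorne \cite{Har1974} conjectured that $X$ is a complete intersection whenever $n>2c$, and so \eqref{1.1} is expected throughout this range. Our first result shows that, with no hypothesis on the codimension, a manifold of Picard number one satisfies \eqref{1.1} unless its degree is exponentially large in its dimension.

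\begin{theorem}\label{theorem1.1}
Let $X\subseteq \dbP^{n+c}$ be a non-degenerate manifold of dimension $n$, degree $d$ and Picard number one. Then
$$d\ge 2^{\min\{c,\,\lfloor n/4\rfloor+1\}}.$$
In particular, one has $c\le \log_2d$ whenever $d\le 2^{n/4}$.
\end{theorem}

An exponential restriction on $d$ is unavoidable here. The Grassmannian of lines in $\dbP^r$ has Picard number one, and in its Pl\"ucker embedding one has
\begin{equation}\label{1.2}
n=2r-2,\qquad c=\binom{r-1}{2},\qquad d=\frac{1}{r}\binom{2r-2}{r-1}<2^n.
\end{equation}

The earlier results known to us that apply in arbitrary codimension require $d$ to be bounded by a linear function of $n+c$. Ionescu classified manifolds with $d\le 2c+1$ in \cite{Ion1985}. In \cite{Ion2008} he treated linearly normal manifolds with $d\le n+c$, the Fano manifolds of Picard number one forming a single class in his list. Bertram, Ein and Lazarsfeld \cite{BEL1991} proved that $X$ is a complete intersection when $d\le (n+c)/(2c)$, and this yields \eqref{1.1} once $n$ is exponentially large in terms of $c$. Ionescu and Russo \cite{IR2013} proved Hartshorne's conjecture for manifolds cut out by quadrics.

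The proof of Theorem \ref{theorem1.1} starts from the fact that cutting by a tangent hyperplane doubles multiplicities and preserves degrees. It follows that each point of $X$ lies on a subvariety of codimension at most $\log_2d$ which is contained in a linear space of dimension $n$. Such subvarieties are so nearly linear that the relation of meeting one another is transitive among them. They therefore partition $X$, and the general member of the partition is a manifold. Any two tangent spaces to this manifold have a large intersection, and Zak's theorems then force it to have small codimension in its span.

The Picard number serves only to show that the partition is trivial. Without this hypothesis, the argument gives a structure theorem.

\begin{theorem}\label{theorem1.2}
Let $X$ be a projective manifold of dimension $n$ and degree $d\le 2^{n/5}$. Then there is a dense Zariski open set $U\subseteq X$, and a smooth proper surjective morphism $\pi:U\to B$ with connected fibres, having the following property. If $b=\dim B$, and $e$ is the codimension of a fibre of $\pi$ in its linear span, then $b+e\le \log_2d$ and
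\begin{equation}\label{1.3}
d\ge 2^e\binom{n-b-e}{b}.
\end{equation}
\end{theorem}

The Segre product of $\dbP^b$ with a smooth complete intersection of $e$ quadrics, of dimension $n-b$, has degree $2^e\binom{n}{b}$, so that \eqref{1.3} is nearly sharp. Theorem \ref{theorem1.2} may be compared with the work of Ein \cite{Ein1985} and Sato \cite{Sat1997} on manifolds swept out by large linear spaces. In our setting, however, $X$ need not contain a single line.

For manifolds of small codimension, such as the fibres just described, we obtain more precise information.

\begin{theorem}\label{theorem1.3}
Let $X\subset \dbP^{n+c}$ be a non-degenerate manifold of dimension $n$, codimension $c\ge 1$ and degree $d$. When $n\ge 3c-2$, one has $d\ge 2^c$. When $n\ge 3c$, either $X$ is a complete intersection of $c$ quadrics, or else $d\ge 3\cdot 2^{c-1}$.
\end{theorem}

The final bound is attained by an intersection of $c-1$ quadrics and a cubic. Our results fall short of a complete classification in three respects. We do not prove \eqref{1.1} in the remaining part $2c<n<3c-2$ of Hartshorne's range. We prove neither that the fibres in Theorem \ref{theorem1.2} are always complete intersections, nor that $\pi$ extends to all of $X$. Finally, a constant factor separates the exponents $n/4$ and $n/5$ from the limit imposed by \eqref{1.2}.

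In \S2 we bound the degree by means of tangent linear sections. The partition of $X$ is constructed in \S3, and its general member is examined in \S4. We study the second fundamental form in \S5, and deduce the three theorems in \S6.

We work over $\dbC$. Varieties are reduced and irreducible, and a manifold is a non-singular projective variety. A variety is non-degenerate when it lies in no hyperplane. We write $\langle Y\rangle$ for the linear span of $Y$, and $T_x$ for the embedded projective tangent space to $X$ at $x$.

\section{An auxiliary degree estimate}
We need two standard facts about multiplicities (see \cite[Chapter 12]{Ful1998}). First, the multiplicity of an effective cycle in projective space at a point is at most its degree. Second, let $Z$ be a projective variety of positive dimension, let $x\in Z$, and let $\grm$ be the maximal ideal of $\calO_{Z,x}$. Suppose that $G$ is a hypersurface of degree $u$, not containing $Z$, whose local equation lies in $\grm^v$. Then the cycle $G\cdot Z$ satisfies
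\begin{equation}\label{2.1}
\deg (G\cdot Z)=u\deg Z\quad \text{and}\quad \mult_x(G\cdot Z)\ge v\mult_xZ.
\end{equation}
The next argument is the simplest case of the method of hypertangent divisors, due to Pukhlikov \cite{Puk1998}.

\begin{lemma}\label{lemma2.1}
Let $X$ be a projective variety of dimension $n$ and degree $d$, and let $x$ be a non-singular point of $X$. If $X\cap T_x$ has dimension $n-t$ at $x$, then $d\ge 2^t$.
\end{lemma}

\begin{proof}
We construct varieties $X=Z_0\supset Z_1\supset \ldots \supset Z_t$ through $x$ with
\begin{equation}\label{2.2}
\dim Z_i=n-i\quad \text{and}\quad \frac{\mult_xZ_i}{\deg Z_i}\ge \frac{2^i}{d}.
\end{equation}
These conditions hold for $i=0$. Suppose that $Z_i$ has been constructed, with $i<t$. Since $\dim Z_i>n-t$, the variety $Z_i$ is not contained in $T_x$, and so some hyperplane $H$ contains $T_x$ but not $Z_i$. The local equation of $H$ lies in the square of the maximal ideal of $\calO_{X,x}$, and hence in the square of that of $\calO_{Z_i,x}$. By \eqref{2.1}, the ratio of multiplicity to degree for the cycle $H\cdot Z_i$ is at least $2^{i+1}/d$. Both quantities are additive, so the same bound holds for some component of this cycle, and we take this component to be $Z_{i+1}$.

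The ratio in \eqref{2.2} never exceeds $1$, and the lemma follows on putting $i=t$.
\end{proof}

We make use of two theorems of Zak \cite[Chapters I and II]{Zak1993}; see also \cite[\S3.4]{Laz2004}. Let $X\subset \dbP^{n+c}$ be a non-degenerate manifold of dimension $n$ and codimension $c\ge 1$.
\begin{enumerate}
\item[(Z1)] For every hyperplane $H$, the set of $x\in X$ with $T_x\subseteq H$ has dimension at most $c-1$.
\item[(Z2)] The secant variety of $X$ either equals $\dbP^{n+c}$, or has dimension at least $\frac{3}{2}n+1$.
\end{enumerate}
The first of these has the following familiar consequence.

\begin{lemma}\label{lemma2.2}
With $X$ as above, let $L$ be a linear space of codimension $l\ge 1$. When $2l\le n-c+2$, every component of $X\cap L$ has dimension $n-l$. When $2l\le n-c$, the scheme $X\cap L$ is a normal variety.
\end{lemma}

\begin{proof}
Let $S$ be the set of points $x\in X\cap L$ for which $T_x$ and $L$ lie in a common hyperplane. The hyperplanes containing $L$ form a family of dimension $l-1$, so (Z1) gives $\dim S\le l+c-2$. Away from $S$, the scheme $X\cap L$ is smooth of dimension $n-l$. Every component has dimension at least $n-l$, and one of larger dimension must lie in $S$. This would require $n-l+1\le l+c-2$, which proves the first assertion.

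When $2l\le n-c$, it follows that $X\cap L$ is a local complete intersection whose singular locus has codimension at least $2$. It is therefore normal, by Serre's criterion. It is also connected, since $l<n$ (see \cite[\S3.3]{Laz2004}), and hence it is a variety.
\end{proof}

\begin{lemma}\label{lemma2.3}
Let $X\subseteq \dbP^{n+c}$ be a non-degenerate manifold of dimension $n$ and degree $d$. Suppose that $l$ is an integer with $0\le l\le c$ and $2l\le n-c+2$. Then $d\ge 2^l$.
\end{lemma}

\begin{proof}
We may suppose that $l\ge 1$. Take $x\in X$, and a linear space $L\supseteq T_x$ of codimension $l$. By Lemma \ref{lemma2.2}, one has $\dim (X\cap T_x)\le \dim (X\cap L)=n-l$. Now apply Lemma \ref{lemma2.1}.
\end{proof}

\section{Classification of points}
In this section and the next, we fix a manifold $X$ of dimension $n$ and degree $d\ge 2$. We put $j=\lfloor \log_2d\rfloor$, and suppose that
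\begin{equation}\label{3.1}
n\ge 4j.
\end{equation}
We call a closed subvariety $Y\subseteq X$ a {\it flat} when
$$\dim Y\ge n-j\quad \text{and}\quad \dim \langle Y\rangle \le n.$$
By Lemma \ref{lemma2.1}, for each $x\in X$ we may choose a flat $Y_x$ with $x\in Y_x\subseteq T_x$. We write $x\sim x'$ when $Y_x$ and $Y_{x'}$ meet.

\begin{lemma}\label{lemma3.1}
The relation $\sim$ is an equivalence relation, and its graph is Zariski closed in $X\times X$. The class of each point $x$ is connected and contains $Y_x$.
\end{lemma}

\begin{proof}
Since $X$ is non-singular, two flats which meet do so in a set of dimension at least $n-2j$. Suppose that a flat $Y_2$ meets flats $Y_1$ and $Y_3$. The sets $Y_1\cap Y_2$ and $Y_2\cap Y_3$ are closed in the projective space $\langle Y_2\rangle$. By \eqref{3.1}, the sum of their dimensions is at least
$$2n-4j\ge n\ge \dim \langle Y_2\rangle .$$
Thus they intersect, and so $Y_1$ meets $Y_3$. This proves transitivity.

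If $x'\in Y_x$, then $Y_x$ and $Y_{x'}$ meet at $x'$, so the class of $x$ contains $Y_x$. Each class is consequently a union of flats which meet in pairs, and is therefore connected.

To see that the graph is closed, it suffices to prove that
\begin{equation}\label{3.2}
x\sim x'\quad \text{if and only if}\quad \dim (T_x\cap T_{x'})\ge n-2j.
\end{equation}
Put $M=T_x\cap T_{x'}$. If $x\sim x'$, then $M$ contains $Y_x\cap Y_{x'}$, which has dimension at least $n-2j$. Conversely, suppose that $\dim M\ge n-2j$, so that $\dim M\ge 2j$. Since $Y_x$ has codimension at most $j$ in $T_x$, the set $Y_x\cap M$ is non-empty and has codimension at most $j$ in $M$. The same is true of $Y_{x'}\cap M$. These two subsets of $M$ must meet, and \eqref{3.2} follows.
\end{proof}

The passage from such a relation to a fibration is a special case of a construction of Campana \cite{Cam1981}. A short direct argument is available here.

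\begin{lemma}\label{lemma3.2}
There is a dense open set $U\subseteq X$, a non-singular quasi-projective variety $B$ with $\dim B\le j$, and a smooth proper surjective morphism $\pi:U\to B$, each fibre of which is an entire equivalence class.
\end{lemma}

\begin{proof}
Give the graph of $\sim$ its reduced structure. Over a dense open set $V\subseteq X$, its first projection is flat with reduced fibres. We thus obtain a morphism $\phi$ from $V$ to the Hilbert scheme of $X$, which sends each point to its class. Choose a non-empty non-singular open subset $B$ of $\overline{\phi(V)}$ contained in $\phi(V)$. The points $\beta\in B$ correspond to pairwise disjoint classes $F_\beta$.

Let $\Gamma$ be the closure in $B\times X$ of the set of pairs $(\phi(x),x)$ with $x\in \phi^{-1}(B)$. Then $\Gamma$ is a variety, proper and surjective over $B$. It lies in the universal family, so that $x\in F_\beta$ whenever $(\beta,x)\in \Gamma$. The projection $\Gamma\to X$ is therefore injective as well as birational. By Zariski's main theorem, it is an isomorphism onto an open set $U$, and we obtain a proper morphism $\pi:U\to B$.

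Since the classes are disjoint, one has $\pi^{-1}(\beta)=F_\beta\cap U$. This non-empty set is open in $F_\beta$, and it is also closed because $\pi$ is proper. But $F_\beta$ is connected, and hence $\pi^{-1}(\beta)=F_\beta$. By generic smoothness, we may shrink $B$ so that $\pi$ is smooth. Finally, each fibre contains a flat, and so $\dim B\le j$.
\end{proof}

\section{Estimates for the fibres}
Let $F$ be a fibre of the morphism $\pi$ supplied by Lemma \ref{lemma3.2}. It is smooth, connected and projective, and hence is a manifold. We write
$$b=\dim B,\qquad m=\dim F=n-b,\qquad e=\dim \langle F\rangle -m.$$
In this section we bound $\deg F$ from below and from above.

\begin{lemma}\label{lemma4.1}
Suppose that $m\ge 4j$. Then $e\le 2j$ and $\deg F\ge 2^{\min \{e,\,j+1\}}$.
\end{lemma}

\begin{proof}
We may suppose that $e\ge 1$. Let $x,x'\in F$. The flats $Y_x$ and $Y_{x'}$ lie in the manifold $F$, and they meet. Thus
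$$\dim (T_x\cap T_{x'})\ge \dim (Y_x\cap Y_{x'})\ge 2(n-j)-m,$$
and so $T_x$ and $T_{x'}$ span a space of dimension at most $m+2j$. This space contains the tangent spaces to $F$ at $x$ and $x'$. By Terracini's lemma, the dimension of the secant variety of $F$ equals that of the span of two general tangent spaces to $F$. It is therefore at most $m+2j\le \frac{3}{2}m$.

On applying (Z2) to $F\subset \langle F\rangle$, we find that this secant variety fills $\langle F\rangle$, whence $e\le 2j$. The integer $l=\min \{e,j+1\}$ now satisfies
$$2l\le 2j+2\le m-e+2,$$
and the bound for $\deg F$ follows from Lemma \ref{lemma2.3}.
\end{proof}

\begin{lemma}\label{lemma4.2}
Suppose that $m\ge 4j$. Then $n-b-e>b$, and
$$d\ge \binom{n-b-e}{b}\deg F.$$
\end{lemma}

\begin{proof}
Put $k=n-b-e$. Since $b\le j$ and $e\le 2j$, we have $k-b=m-b-e\ge j\ge 1$. When $b=0$ one has $F=X$, and there is nothing more to prove. Suppose then that $b\ge 1$, and put $L=\langle F\rangle$.

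We first show that each component $W$ of $X\cap L$ not contained in $F$ satisfies
\begin{equation}\label{4.1}
\dim W<b+e.
\end{equation}
A closed subset of $L$ disjoint from $F$ has dimension less than $e$. This gives \eqref{4.1} when $W\cap U$ is empty. Otherwise, the fibre of $W\cap U\to B$ through a point outside $F$ is $W\cap F_\beta$, for some fibre $F_\beta\ne F$. This is a closed subset of $L$ disjoint from $F$, and \eqref{4.1} follows again.

Let $\Lambda$ be a general linear space of codimension $b+e$, and write $X'=X\cap \Lambda$ and $F'=F\cap \Lambda$. By Bertini's theorem, these are manifolds of dimensions $k$ and $k-b$, and of degrees $d$ and $\deg F$, respectively. It follows from \eqref{4.1} that $X'\cap L=F'$ as sets. Moreover, the normal bundle of $F'$ in $X'$ is the restriction of that of $F$ in $X$, which is trivial because $F$ is a fibre of a smooth morphism.

Now blow up $X'$ along $F'$. Let $E\cong F'\times \dbP^{b-1}$ be the exceptional divisor, and let $H$ be the pull-back of the hyperplane class. We claim that $H-E$ is nef. The restriction of $-E$ to $E$ is the pull-back $\zeta$ of the hyperplane class of $\dbP^{b-1}$, so $H-E$ is ample on $E$. If $C$ is an irreducible curve not contained in $E$, then its image in $X'$ is not contained in $L$. Choose a hyperplane containing $L$ but not this image. Subtracting $E$ from its pull-back gives an effective divisor of class $H-E$ which does not contain $C$. Hence $(H-E)\cdot C\ge 0$, and the claim follows.

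For $1\le i\le k$, the intersection number $H^{k-i}(-E)^i$ is the negative of the degree of $H^{k-i}\zeta^{i-1}$ on $E$. It therefore equals $-\deg F$ when $i=b$, and vanishes otherwise. A nef divisor has non-negative top self-intersection, by Kleiman's theorem \cite[\S1.4]{Laz2004}, and thus
$$0\le (H-E)^k=d-\binom{k}{b}\deg F.\qedhere$$
\end{proof}

\section{Quadrics at a general point}
We now prepare for the second assertion of Theorem \ref{theorem1.3}. In this section, we take $X\subset \dbP^{n+c}$ to be a non-degenerate manifold of dimension $n$ and degree $d$, with $c\ge 1$ and $n\ge 3c$. The use of (Z1) to control the second fundamental form, and the passage from osculating lines to lines in $X$, follow ideas of Landsberg \cite{Lan1994, Lan1996, Lan1999}.

Choose affine coordinates $(y,z)\in \dbC^n\times \dbC^c$ in which an open piece of $X$ is the graph $z=f(y)$ of a holomorphic map on a ball $\Omega$. For $y\in \Omega$, write
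\begin{equation}\label{5.1}
f(y+v)=f(y)+Df(y)v+q(y;v)+g(y;v)+O(|v|^4).
\end{equation}
Here the components $q_i$ of $q$ are quadratic forms in $v$, and the components $g_i$ of $g$ are cubic forms in $v$. Let $\Delta_y$ be the set of $v\in \dbC^n$ at which the gradients $\nabla_vq_i(y;v)$ $(1\le i\le c)$ are linearly dependent, and let $Q_y\subset \dbC^n$ be the scheme defined by $q(y;v)=0$.

\begin{lemma}\label{lemma5.1}
After replacing $\Omega$ by a smaller ball, one has $\dim \Delta_y\le 2c-2$ for all $y\in \Omega$, and $Q_y$ is a variety of dimension $n-c$.
\end{lemma}

\begin{proof}
Let $P$ be the manifold of pairs $(x,H)$, where $x\in X$ and $H$ is a hyperplane containing $T_x$. Then $\dim P=n+c-1$. Over $\Omega$, the map $\gamma:(x,H)\mapsto H$ takes the form
$$(y,[\lambda])\longmapsto \bigl[ \lambda :-\lambda Df(y):\lambda (Df(y)y-f(y))\bigr],$$
where $\lambda$ is a non-zero row vector of length $c$. The kernel of $d\gamma$ is thus identified with the kernel of the quadratic form $\lambda q(y;\cdot)$.

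Let $P_k$ be the locally closed subset of $P$ on which the kernel of $d\gamma$ has dimension $k$. By generic smoothness, one has $\dim \gamma(P_k)\le n+c-1-k$. By (Z1), the fibres of $\gamma$ have dimension at most $c-1$. Hence $\dim P_k\le n+2c-2-k$. It follows that over a dense Zariski open subset of $X$, the non-empty fibres of $P_k\to X$ have dimension at most $2c-2-k$, for every $k$. We shrink $\Omega$ so that the graph of $f$ lies in this subset. Since $\Delta_y$ is the union of the kernels of the forms $\lambda q(y;\cdot)$, we obtain $\dim \Delta_y\le 2c-2$.

Every component of $Q_y$ has dimension at least $n-c$, and $Q_y$ is smooth of this dimension outside $\Delta_y$. As $2c-2\le n-c-2$, it is a complete intersection which is non-singular in codimension one, and so it is normal. Being a cone, it is connected, and is therefore a variety.
\end{proof}

\begin{lemma}\label{lemma5.2}
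Suppose that $d<3\cdot 2^{c-1}$, and let $x=(y,f(y))$ with $y\in \Omega$. Then the scheme $X\cap T_x$ is a complete intersection of $c$ quadrics in $T_x$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma2.2}, the scheme $W=X\cap T_x$ is a variety of dimension $n-c$ and degree $d$. Use $v$ as an affine coordinate on $T_x$. By \eqref{5.1}, the equations of $W$ near $x$ are
\begin{equation}\label{5.2}
q_i(y;v)+g_i(y;v)+O(|v|^4)=0\quad (1\le i\le c).
\end{equation}
Their initial forms constitute a regular sequence, by Lemma \ref{lemma5.1}. The tangent cone to $W$ at $x$ is therefore $Q_y$, and $\mult_xW=2^c$.

Suppose that some $g_i(y;\cdot)$ does not vanish identically on $Q_y$. Then \eqref{5.2} shows that $q_i(y;\cdot)$ lies in $\grm^3\setminus \grm^4$, where $\grm$ is the maximal ideal of $\calO_{W,x}$. The quadric $q_i=0$ in $T_x$ thus does not contain $W$, and by \eqref{2.1} it cuts out a cycle of degree $2d$ having multiplicity at least $3\cdot 2^c$ at $x$. This contradicts the hypothesis on $d$. The argument applies at every point of $\Omega$, and so $g$ vanishes on the set
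$$\Sigma=\{ (y',v)\in \Omega\times \dbC^n:q(y';v)=0\}.$$

Fix $v\in Q_y\setminus \Delta_y$. Near $(y,v)$, the equations of $\Sigma$ have independent differentials. The vector field $\sum_kv_k\partial/\partial y_k$ sends $q_i$ to $3g_i$, and is consequently tangent to $\Sigma$ there. Its integral curve $(y+tv,v)$ therefore stays in $\Sigma$ for small $t$, so that
$$\frac{d^2}{dt^2}f(y+tv)=2q(y+tv;v)=0.$$
Hence the line through $x$ in $T_x$ with direction $v$ lies in $X$.

These directions are dense in $Q_y$, and so $W$ contains the closure of $Q_y$ in $T_x$. Both are varieties of dimension $n-c$, and thus they coincide. The homogeneous ideal of this closure is generated by the forms $q_i(y;\cdot)$, which proves the lemma.
\end{proof}

\section{The proof of Theorems \ref{theorem1.1}, \ref{theorem1.2} and \ref{theorem1.3}}
The first two theorems are trivial when $d=1$. In proving them we suppose that $d\ge 2$, and use the notation of \S\S3 and 4. Whenever $m\ge 4j$, Lemmata \ref{lemma4.1} and \ref{lemma4.2} combine to give
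$$2^{j+1}>d\ge 2^{\min \{e,\,j+1\}}\binom{n-b-e}{b}.$$
The binomial coefficient here is at least $1$. Thus, under the same condition, we have
\begin{equation}\label{6.1}
e\le j\quad \text{and}\quad d\ge 2^e\binom{n-b-e}{b}.
\end{equation}

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
The hypothesis gives $n\ge 5j$, so Lemma \ref{lemma3.2} provides a morphism $\pi:U\to B$ with $b\le j$. Then $m=n-b\ge 4j$, and \eqref{1.3} follows from \eqref{6.1}. Moreover, we have $n-b-e\ge 3j\ge 2b$, so that the binomial coefficient in \eqref{1.3} is at least $2^b$. Hence $b+e\le \log_2d$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
We may suppose that $d<2^{\lfloor n/4\rfloor+1}$. Then $n\ge 4j$, and Lemma \ref{lemma3.2} again applies. If $b\ge 1$, choose a prime divisor in $B$, and let $D$ be the closure in $X$ of its inverse image. A fibre over a point outside this prime divisor is a projective variety of positive dimension which is disjoint from $D$. However, since $X$ has Picard number one, the divisor $D$ is numerically a positive multiple of the hyperplane class, and so meets every curve in $X$. This contradiction shows that $b=0$. Thus $F=X$, so that $m=n$ and $e=c$, and \eqref{6.1} yields $d\ge 2^c$.
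\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
The first assertion is the case $l=c$ of Lemma \ref{lemma2.3}. Suppose next that $n\ge 3c$ and $d<3\cdot 2^{c-1}$. Take $x$ as in Lemma \ref{lemma5.2}, and choose linear spaces
$$T_x=L_c\subset L_{c-1}\subset \ldots \subset L_0=\dbP^{n+c},$$
with $L_i$ of codimension $i$. By Lemma \ref{lemma2.2}, each scheme $X_i=X\cap L_i$ is a variety of dimension $n-i\ge 2$. Let $\calI_i$ be its ideal sheaf in $L_i$. We show by descending induction that $X_i$ is a complete intersection of $c$ quadrics in $L_i$. The case $i=c$ is Lemma \ref{lemma5.2}.

Suppose that the assertion holds for $X_{i+1}$. Then $H^1(\calI_{i+1}(u))=0$ for every integer $u$. Let $h$ be the linear form defining $L_{i+1}$ in $L_i$. Multiplication by $h$ gives the exact sequence
$$0\longrightarrow \calI_i(u-1)\longrightarrow \calI_i(u)\longrightarrow \calI_{i+1}(u)\longrightarrow 0,$$
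and hence a surjection $H^1(\calI_i(u-1))\to H^1(\calI_i(u))$. These groups vanish for negative $u$, because $X_i$ is a variety of positive dimension, and so they vanish for all $u$. The homogeneous ideals therefore satisfy $I(X_{i+1})\cong I(X_i)/hI(X_i)$. By the graded form of Nakayama's lemma, the ideal $I(X_i)$ is generated by $c$ quadrics. This completes the induction, and the theorem follows on taking $i=0$.
\end{proof}

\end{document}
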